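\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\mcV}{\mathcal{V}}
\newcommand{\mcY}{\mathcal{Y}}
\newcommand{\mcZ}{\mathcal{Z}}
\newcommand{\sfU}{\mathsf{U}}
\newcommand{\sfF}{\mathsf{F}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\TV}{\mathrm{TV}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent$\rhd$ \textbf{\textsf{#1}}}

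\begin{document}

\begin{center}
{\LARGE\sffamily\bfseries Mixing in total variation for the Navier--Stokes\\[0.15cm] equations with smooth noise in dimensions 2 and 3}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.7cm}

\begin{center}
\begin{minipage}{0.82\textwidth}
\small\textbf{\textsf{Abstract.}} The strong Feller property of the stochastic Navier--Stokes equations, and with it the ergodic theory of their Markov solutions in dimension $3$, has so far required a noise of finite spatial regularity that misses at most finitely many Fourier modes. We prove that every Markov solution on the torus of dimension $2$ or $3$ has a unique invariant probability measure, to which it converges exponentially fast in total variation, for a class of noises that may be analytic in space and may miss a positive proportion of the modes. The proof rests on a coupling by change of measure that makes two solutions meet in an arbitrarily short time. When finitely many modes are missed, the same coupling gives the strong Feller property.
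\end{minipage}
\end{center}

\section{Introduction}

Fix $d\in\{2,3\}$ and denote by $H$ the space of square integrable, divergence free vector fields with zero mean on the torus $(\bbR/2\pi\bbZ)^d$. Write $|\cdot|$ for its norm, $\sfP$ for the orthogonal projection onto $H$, and set $A=-\Delta$ and $B(u,v)=\sfP(u\cdot\nabla v)$. The randomly forced Navier--Stokes equations read
\begin{equation}\label{EqNS}
du+\big(Au+B(u,u)\big)dt=Q\,dW,
\end{equation}
where $W$ is a cylindrical Wiener process on $H$ and $Q$ is a Fourier multiplier with symbol $q_k=q_{-k}\geq0$. Any positive viscosity reduces to this case by scaling. In dimension $2$ this equation defines a Markov semigroup, and Hairer \& Mattingly \cite{HM06,HM08} showed that a few well-chosen forced modes make it exponentially mixing in a Wasserstein distance. Convergence in total variation and the strong Feller property are much less understood. Following Flandoli \& Maslowski \cite{FM}, they were obtained in \cite{Fer,GM} for symbols $q_k$ that are bounded below by a power of $|k|$. This excludes every force that is $C^\infty$ in space. Some lower bound is to be expected, since the linear equation is not strong Feller when $q_k=e^{-|k|^3}$; see Section 3 of \cite{HM06}.

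In dimension $3$ ergodicity itself is at stake. For $x$ in $V=D(A^{1/2})$ there is a unique strong solution $u^x$, up to a lifetime $\tau^x>0$ that is not known to be infinite. Da Prato \& Debussche \cite{DD} and Flandoli \& Romito \cite{FR} built Markov processes out of the weak solutions. Their unique ergodicity and exponential mixing were proved in \cite{DD,Oda,Rom08} when all the modes are forced, and in \cite{RX,ADX} when finitely many are missed. All these works go through a short time smoothing estimate that needs a polynomial lower bound on $q_k$. To our knowledge it has remained open whether Equation \eqref{EqNS} is strong Feller in dimension $2$, or uniquely ergodic in dimension $3$, for even one spatially smooth noise. We answer both questions.

\smallskip

Let $\mcZ=\{k\in\bbZ^d\setminus\{0\}\,;\,q_k=0\}$ be the set of unforced modes. Our assumptions are as follows.

\begin{itemize}
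\item[\textbf{(H1)}] One has $\sum_k|k|^4q_k^2<\infty$, and $q_k\geq e^{-\omega(|k|^2)}$ for all $k\notin\mcZ\cup\{0\}$, for a non-decreasing function $\omega\geq0$ such that
$$
\int_1^\infty\frac{\omega(\lambda)}{\lambda^2}\,d\lambda<\infty.
$$
\item[\textbf{(H2)}] There are linearly independent vectors $m_1,\dots,m_d\in\bbZ^d$ such that the $2d+1$ translates of $\mcZ\cup\{0\}$ by $0,\pm m_1,\dots,\pm m_d$ are pairwise disjoint.
\end{itemize}

\noindent Assumption (H1) allows $q_k=e^{-|k|^\alpha}$ for any $0<\alpha<2$. Assumption (H2) holds for every finite $\mcZ$: take for the $m_j$ a large multiple of the canonical basis. It also holds if $\mcZ\cup\{0\}$ is the lattice $\{k_1+2k_2\equiv0\bmod 5\}$ in dimension $2$, or the lattice $\{k_1+2k_2+3k_3\equiv0\bmod 7\}$ or the plane $\{k_3=0\}$ in dimension $3$.

Set $\sigma^2=\operatorname{Tr}Q^2$ and write $\|\cdot\|$ for the norm of $V$. We call \emph{Markov solution} a family of probability kernels $\mcP_t(x,\cdot)$ on $H$, measurable in $(t,x)$, with the following three properties.

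\begin{itemize}
\item[\textbf{(M1)}] For each $x\in H$ and almost every $s>0$, one has $\mcP_{s+t}(x,\cdot)=\int\mcP_s(x,dy)\mcP_t(y,\cdot)$ for all $t\geq0$.
\item[\textbf{(M2)}] $\int|y|^2\,\mcP_t(x,dy)+2\int_0^t\!\int\|y\|^2\,\mcP_s(x,dy)\,ds\leq|x|^2+\sigma^2t$ for all $x\in H$ and $t\geq0$.
\item[\textbf{(M3)}] $\mcP_t(x,\Gamma)\geq\bbP(t<\tau^x,\,u^x_t\in\Gamma)$ for all $x\in V$, $t>0$ and Borel sets $\Gamma\subset H$.
\end{itemize}

\noindent In dimension $2$ the strong solutions are global, and $\mcP_t$ will always be the usual semigroup. In dimension $3$ the selections of Flandoli \& Romito are Markov solutions. They exist for any trace class noise and satisfy (M1) and (M2) by construction \cite[Theorem 4.1]{FR}. Property (M3) is weak-strong uniqueness, which involves no lower bound on the noise; see \cite[Theorem 5.12]{FR} and \cite{Rom11}. Our proofs use nothing about weak solutions beyond (M1)--(M3).

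\begin{thm}\label{ThmMixing}
Assume \emph{(H1)} and \emph{(H2)}. Every Markov solution has a unique invariant probability measure $\mu$. There are constants $C,c>0$, depending only on $Q$, such that
$$
\big\|\mcP_t(x,\cdot)-\mu\big\|_\TV\leq C\,(1+|x|^2)\,e^{-ct}\qquad(x\in H,\ t\geq0).
$$
\end{thm}

\begin{thm}\label{ThmFeller}
Assume \emph{(H1)} and that $\mcZ$ is finite. For every Markov solution and every $t>0$, the map $x\mapsto\mcP_t(x,\cdot)$ is continuous in total variation, on $H$ if $d=2$ and on $V$ if $d=3$.
\end{thm}

The strategy comes from Bailleul's proof of the uniqueness of the $\Phi^4_3$ measure on a closed manifold \cite{Bai}. He adds to one of two solutions a drift strong enough to overcome the nonlinear terms, so that the two become equal by a fixed time. The size of the drift has a deterministic bound, so Girsanov's theorem removes it. Uniqueness and the strong Feller property then come from the same coupling. His noise is white in space, and any square integrable drift can be removed. Ours only tolerates drifts that are extremely smooth and vanish on $\mcZ$. We therefore act on finitely many modes at a time, and double the spectral cut-off at a convergent sequence of times. The unforced modes are steered through the nonlinearity.

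Section \ref{SectionUniqueness} constructs the coupling and proves Theorem \ref{ThmMixing}. Section \ref{SectionFeller} proves Theorem \ref{ThmFeller}. The deterministic results that they use are established afterwards, in Sections \ref{SectionDamping} and \ref{SectionUnforced}. Section \ref{SectionLimit} shows that the integral condition in (H1) cannot be replaced by the condition $\omega(\lambda)=o(\lambda)$ of the linear theory in any argument that only uses the size of the nonlinear term. We do not treat finite dimensional noises, and we do not claim that two Markov solutions in dimension $3$ have the same invariant measure.

\smallskip

Earlier proofs of ergodicity for \eqref{EqNS} follow one of two routes.
\begin{itemize}
\item[--] Gradient estimates of Bismut--Elworthy--Li type, supplemented as in \cite{EH} by Malliavin calculus when some modes are missed. They work in a short time, but they match the regularity of the solution with the decay of $q_k$.
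\item[--] Asymptotic coupling, based on the Foias--Prodi estimate \cite{FP}; see \cite{EMS,BKL,Hai02,KS}, and \cite{LLL} for a recent instance. Smooth noises are allowed, but the solutions only meet at infinite time. This gives no information in total variation, and it is not available when strong solutions may blow up.
\end{itemize}
Our coupling has the advantages of both. Couplings by change of measure go back to Arnaudon, Thalmaier \& Wang \cite{ATW}; see \cite{Wang}. Trading a growing control cost against a growing dissipation on shrinking time intervals is the method of Lebeau \& Robbiano \cite{LR}, turned into finite time feedback laws in \cite{CN,Xia}. Steering an unforced variable by a forced one is known as backstepping, and was used for asymptotic couplings in \cite{Hai02}.

\medskip

\noindent\textbf{Notation} -- {\it We set $H^s=D(A^{s/2})$, with norm $\|x\|_s=|A^{s/2}x|$. We write $\sfU$ for the projection on the modes in $\mcZ$, $\sfF=1-\sfU$ for the projection on the forced modes, and $\Pi_\Lambda$ for the projection on the modes $|k|^2\leq\Lambda$. The point of the torus is denoted by $\xi$. For a signed measure, $\|\lambda\|_\TV=\sup_\Gamma|\lambda(\Gamma)|$. We set
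$$
z_t=\int_0^te^{-(t-r)A}Q\,dW_r,\qquad z^h_t=\int_0^te^{-(t-r)A}h_r\,dr.
$$
Under (H1) the process $z$ is continuous in $H^2$. The strong solution is $u^x=S(x,z)$, where $S$ is the deterministic solution map of Lemma \ref{LemLocal}; it is defined for $x\in H^{3/4}$. We set $u^x_t=\dagger$ for $t\geq\tau^x$ and write $\mcS_t(x,\cdot)$ for the law of $u^x_t$. This is a Markov semigroup on $H^{3/4}\cup\{\dagger\}$.}

\section{Uniqueness of the invariant measure}\label{SectionUniqueness}

Suppose for a moment that all the modes are forced. Let $u$ solve \eqref{EqNS}, and let $v$ solve the same equation with the additional drift $-\Lambda\Pi_\Lambda(v-u)$. For large $\Lambda$ the difference $v-u$ decays at a rate of order $\Lambda$. The Cameron--Martin norm of the drift is about $e^{\omega(\Lambda)}|v-u|$. After a time of order $\omega(2\Lambda)/\Lambda$, the difference is thus small enough to pay for a drift with twice the cut-off. The integral condition in (H1) says that these waiting times are summable along $\Lambda=2^n$. So the two solutions meet in finite time, at a finite cost.

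To reach the unforced modes we need the linearized equation to connect them to the forced ones. For $x\in H^2$ define a bounded operator on $H$ by
$$
\mcD_xw=A^{-1/2}\big(B(x,w)+B(w,x)\big).
$$
We say that $x$ is \emph{regular} if there is $c>0$ such that
\begin{equation}\label{EqRegular}
|\sfF\mcD_x^*\zeta|\geq c\,|\zeta|\qquad(\zeta\in\sfU H).
\end{equation}
Every point is regular when $\mcZ$ is empty. We use three results that are proved later. Theorem \ref{ThmDamping} gives, near a regular point, a feedback on the forced modes that damps the difference of two solutions at any prescribed rate. Proposition \ref{PropRegular} exhibits a regular point $a$. Proposition \ref{PropAccess} says that strong solutions reach every open set of $H^2$ with positive probability.

\begin{thm}\label{ThmCoupling}
Assume \emph{(H1)} and let $x\in H^2$ be regular. For every $\epsilon>0$ there are a time $T\in(0,\epsilon)$ and a neighbourhood $O$ of $x$ in $H^2$ such that $\mcS_T(x,\{\dagger\})\leq\epsilon$ and
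$$
\big\|\mcS_T(x',\cdot)-\mcS_T(x,\cdot)\big\|_\TV\leq\epsilon\qquad(x'\in O).
$$
\end{thm}

\begin{proof}
Let $\eta,K,\gamma_0,C_0$, the linear maps $\mcY_\gamma$ and the quadratic forms $\mcV_\gamma$ be given by Theorem \ref{ThmDamping}. Set $\rho=\min(\eta/4,1)$. By Lemma \ref{LemLocal}(b) there is $T_0\in(0,1]$ with the following property, for $t\leq T_0$ and any continuous path $\tilde z$ in $H^2$ started from $0$:
\begin{equation}\label{EqStay}
\|x'-x\|_2\leq\rho,\quad\sup_{[0,t]}\|\tilde z\|_2\leq2\rho\quad\Longrightarrow\quad
\begin{array}{l}S(x',\tilde z)\text{ lives beyond time }t,\text{ and}\\ \sup_{[0,t]}\|S(x',\tilde z)-x\|_2\leq\eta.\end{array}
\end{equation}
Since $Q$ is bounded from $H$ to $H^2$, there is $\ell_0>0$ such that $\int_0^t|Q^{-1}h|^2\leq\ell_0^2$ implies $\sup_{[0,t]}\|z^h\|_2\leq\rho$, for $t\leq1$. Here $Q^{-1}$ acts on the forced modes. Finally let
$$
\theta=\inf\big\{t\geq0\,;\,\|z_t\|_2\geq\rho\big\}.
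$$
This stopping time is almost surely positive.

\step{Step 1 -- The coupling.} Set
$$
\Lambda_n=K2^n,\qquad\omega_n=\omega(\Lambda_n),\qquad\delta_n=2^{1-n}\big(2\omega_{n+1}+\log(4C_0)\big).
$$
Assumption (H1) and the monotonicity of $\omega$ give $\sum\delta_n<\infty$. Take $N$ so large that $2^N\geq\gamma_0$ and that $T=\sum_{n\geq N}\delta_n$ satisfies
$$
T<\min(T_0,\epsilon),\qquad\bbP(\theta\leq T)\leq\epsilon/2.
$$
By \eqref{EqStay} we already have $\mcS_T(x,\{\dagger\})\leq\epsilon$. Put $t_N=0$ and $t_{n+1}=t_n+\delta_n$.

Write $u=u^x$ and let $\|x'-x\|_2\leq\rho$. Up to time $T\wedge\theta$ we solve, on the successive intervals $[t_n,t_{n+1})$, the equation
\begin{equation}\label{EqControlled}
dv+\big(Av+B(v,v)\big)dt=h\,dt+Q\,dW,\qquad h=-\Lambda_n\Pi_{\Lambda_n}\mcY_{2^n}(v-u),\qquad v_0=x'.
\end{equation}
On each interval the new term is a bounded linear function of $v-u$ in $H^2$. The Picard iteration of Lemma \ref{LemLocal} thus gives a unique adapted solution for as long as $\|v\|_2$ stays bounded. It satisfies $v=S(x',z+z^h)$.

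Let $t^*$ be the supremum of the times $t<T\wedge\theta$ such that $v$ is defined on $[0,t]$ and $\int_0^t|Q^{-1}h|^2\leq\ell_0^2$. Before $t^*$, both $u$ and $v$ stay within $\eta$ of $x$ by \eqref{EqStay}. The noise cancels in the equation for $w=v-u$, so Theorem \ref{ThmDamping} applies. Writing $E_n=\mcV_{2^n}(w_{t_n})$, we get
\begin{equation}\label{EqStage}
\mcV_{2^n}(w_t)\leq e^{-2^{n-1}(t-t_n)}E_n\qquad(t_n\leq t\leq t_{n+1},\ t<t^*).
\end{equation}
Since $\mcV_{2\gamma}\leq C_0\mcV_\gamma$, the choice of $\delta_n$ yields $E_{n+1}\leq\frac14e^{-2\omega_{n+1}}E_n$. By induction,
\begin{equation}\label{EqInduction}
e^{2\omega_n}E_n\leq4^{N-n}e^{2\omega_N}E_N\qquad(t_n<t^*).
\end{equation}
On the $n$-th interval $h$ is carried by forced modes with $|k|^2\leq\Lambda_n$. Hence
$$
|Q^{-1}h_t|^2\leq\Lambda_n^2\,e^{2\omega_n}\,\mcV_{2^n}(w_t).
$$
Integrating \eqref{EqStage} and using \eqref{EqInduction}, we obtain
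\begin{equation}\label{EqCost}
\int_0^{t^*}|Q^{-1}h_t|^2\,dt\leq2K^2e^{2\omega_N}E_N\sum_{n\geq N}2^n4^{N-n}\leq L^2|x'-x|^2,
\end{equation}
for a deterministic constant $L$ independent of $x'$. Let $O$ be the set of $x'$ with $\|x'-x\|_2<\rho$ and $L|x'-x|<\min(\ell_0,\epsilon)$. For $x'\in O$ the bound \eqref{EqCost} is strictly smaller than $\ell_0^2$, and $v$ is bounded in $H^2$ before $t^*$. It follows that $t^*=T\wedge\theta$.

Set $h=0$ after time $T\wedge\theta$, and extend $v$ as $S(x',z+z^h)$. On the event $\{\theta>T\}$, both $u$ and $v$ are continuous on $[0,T]$ by \eqref{EqStay}. Moreover $\|w_t\|_{-1}^2\leq C_0E_n$ on $[t_n,t_{n+1}]$, and $E_n$ tends to $0$. Therefore
\begin{equation}\label{EqMeet}
v_T=u_T\quad\text{on the event }\{\theta>T\}.
\end{equation}

\step{Step 2 -- The change of measure.} The process $g=Q^{-1}h$ is adapted, and $\int_0^T|g|^2\leq\epsilon^2$ by \eqref{EqCost}. Novikov's criterion is satisfied, so
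$$
d\bbQ=\exp\Big(-\int_0^T\langle g,dW\rangle-\frac12\int_0^T|g|^2\,dt\Big)\,d\bbP
$$
is a probability measure under which $W+\int_0^\cdot g$ is a cylindrical Wiener process \cite[Theorem 10.14]{DZ}. The stochastic convolution of this process is $z+z^h$. So $v_T$ has law $\mcS_T(x',\cdot)$ under $\bbQ$. The relative entropy of $\bbP$ with respect to $\bbQ$ is at most $\epsilon^2/2$, and Pinsker's inequality gives $\|\bbP-\bbQ\|_\TV\leq\epsilon/2$. With \eqref{EqMeet} we conclude that
$$
\big|\bbQ(v_T\in\Gamma)-\bbP(u_T\in\Gamma)\big|\leq\|\bbP-\bbQ\|_\TV+\bbP(\theta\leq T)\leq\epsilon
$$
for every Borel set $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMixing}]
We show that the kernels $\mcP_t$, for $t\in[1,2]$, are strict contractions in a weighted norm. Some care is then needed with the exceptional times in (M1).

\step{Step 1 -- Overlap of the transition probabilities.} We claim that for every $r>0$ there is $\alpha>0$ such that
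\begin{equation}\label{EqOverlap}
\big\|\mcP_t(x,\cdot)-\mcP_t(x',\cdot)\big\|_\TV\leq1-\alpha\qquad(|x|,|x'|\leq r,\ 1\leq t\leq2).
\end{equation}
Apply Theorem \ref{ThmCoupling} at the regular point $a$ with $\epsilon=1/8$, and let $T$ and the open set $O$ be as there. Set $r'=(2r^2+\sigma^2)^{1/2}$. The function $(s,y)\mapsto\mcS_s(y,O)$ is positive on $(0,\infty)\times H^{3/4}$ by Proposition \ref{PropAccess}. It is lower semicontinuous by Lemma \ref{LemLocal}(a) and Fatou's lemma. It therefore has a lower bound $4\alpha>0$ on the compact set $[\frac14,2]\times\{\|y\|\leq r'\}$.

By (M1),
$$
\mcP_t(x,\cdot)=2\int_0^{1/2}\!\!\int\mcP_s(x,dy)\,\mcP_{t-s}(y,\cdot)\,ds.
$$
By (M2) and Markov's inequality, the probability measure $2\,\mcP_s(x,dy)\,ds$ gives mass at least $1/2$ to $\{\|y\|\leq r'\}$. For such $y$, property (M3) gives
$$
\mcP_{t-s}(y,\Gamma)\geq\int_O\mcS_{t-s-T}(y,dy')\,\mcS_T(y',\Gamma)\qquad(\Gamma\subset H).
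$$
Thus $\mcP_t(x,\cdot)\geq2\alpha\,\nu$, where $\nu$ is the restriction to $H$ of a mixture of the measures $\mcS_T(y',\cdot)$, $y'\in O$. Such a measure $\nu$ has mass at least $3/4$, and two of them are at distance at most $1/4$. So two of them have a common part of mass at least $1/2$. This proves \eqref{EqOverlap}.

\step{Step 2 -- Contraction.} Let $m(t)=\int|y|^2\mcP_t(x,dy)$ and $t\in[1,2]$. Properties (M1) and (M2) give $m(t)\leq m(s)+2\sigma^2$ for almost every $s\in[0,1]$. Average over $s$ and use (M2) again to get
$$
m(t)\leq\tfrac12|x|^2+\kappa,\qquad\kappa=3\sigma^2.
$$
We now argue as in \cite{HM11}. Take $\alpha$ from \eqref{EqOverlap} with $r^2=8\kappa$, put $\beta=\alpha/(2\kappa)$, and set
$$
\|\lambda\|_{(\beta)}=\int(1+\beta|x|^2)\,|\lambda|(dx).
$$
With $\Sigma=|x|^2+|x'|^2$ we have
$$
\big\|\mcP_t(x,\cdot)-\mcP_t(x',\cdot)\big\|_{(\beta)}\leq2\big\|\mcP_t(x,\cdot)-\mcP_t(x',\cdot)\big\|_\TV+\beta\big(\tfrac12\Sigma+2\kappa\big).
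$$
This is at most $2+\frac34\beta\Sigma$ if $\Sigma\geq8\kappa$, and at most $2-\alpha+\frac12\beta\Sigma$ otherwise. In both cases it is at most $\vartheta(2+\beta\Sigma)$, for a constant $\vartheta<1$. Let $N(t)$ be the norm of $\lambda\mapsto\lambda\mcP_t$ on the signed measures of zero mass, equipped with $\|\cdot\|_{(\beta)}$. Integrating over the positive and negative parts of $\lambda$, we get $N(t)\leq\vartheta$ on $[1,2]$. By (M2), $N$ is bounded on $[0,2]$.

\step{Step 3 -- Conclusion.} For fixed $\lambda$ and $t>2$, property (M1) and Fubini's theorem give $\lambda\mcP_t=(\lambda\mcP_s)\mcP_{t-s}$ for almost every $s\in[1,2]$. So $N(t)\leq\vartheta\sup_{[t-2,t-1]}N$, whence $N(t)\leq Ce^{-ct}$.

Given $x$ and $t\leq t'\leq t+1$, choose $t''\in(t+1,t+2)$ such that $t''-t$ and $t''-t'$ are not exceptional for $x$. Then
$$
\delta_x\mcP_{t''}-\delta_x\mcP_t=(\delta_x\mcP_{t''-t}-\delta_x)\mcP_t,
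$$
and likewise with $t'$ in place of $t$. Hence $\|\delta_x\mcP_t-\delta_x\mcP_{t'}\|_{(\beta)}\leq C(1+|x|^2)e^{-ct}$. So $\delta_x\mcP_t$ converges at this rate to a probability measure $\mu$ with a finite second moment. The limit does not depend on $x$, since $N(t)$ tends to $0$. Letting $s$ go to infinity along non-exceptional times in (M1) shows that $\mu\mcP_t=\mu$ for all $t$. Finally any invariant probability measure $\mu'$ satisfies $\mu'=\int\mu'(dx)\mcP_t(x,\cdot)$, and the right hand side converges to $\mu$.
\end{proof}

\section{Strong Feller property}\label{SectionFeller}

Theorem \ref{ThmCoupling} gives continuity at the regular points. When $\mcZ$ is finite, the noise moves the solution into the set of regular points at once.

\begin{proof}[Proof of Theorem \ref{ThmFeller}]
Recall that (H2) holds since $\mcZ$ is finite.

\step{Step 1 -- The solution is regular at almost all times.} Let $x\in H^{3/4}$. We claim that almost surely $u^x_t$ is regular for almost every $t<\tau^x$. We may assume that $\mcZ$ is not empty. Let $\sfF_1\leq\sfF$ be the projection on the modes $k\pm m_j$ with $k\in\mcZ$, and set
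$$
p(y)=\det\big(\sfU\mcD_y\sfF_1\mcD_y^*\big|_{\sfU H}\big).
$$
This is a homogeneous polynomial in finitely many Fourier coefficients of $y$, of degree $n=2\dim\sfU H$. Any $y\in H^2$ with $p(y)\neq0$ is regular. By Proposition \ref{PropRegular}, the point $a$ is in the range of $Q$ and $p(a)\neq0$. The $n$-th derivative of $p$ in the direction $a$ is the non-zero constant $n!\,p(a)$.

For any polynomial $f$ in finitely many Fourier coefficients, $f(u^x)$ is a continuous semimartingale on $[0,\tau^x)$, with bracket $|Q\nabla f(u^x_t)|^2dt$. By the occupation times formula the bracket does not charge the set of times where $f(u^x_t)=0$. At almost every such time we thus have
$$
\partial_af(u^x_t)=\big\langle Q\nabla f(u^x_t),Q^{-1}a\big\rangle=0.
$$
Apply this to $f=p,\partial_ap,\dots,\partial_a^{n-1}p$. At almost every time where $p(u^x_t)=0$, the constant $\partial_a^np$ would vanish. These times therefore form a null set.

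\step{Step 2 -- Continuity for the strong solutions.} The total variation distance does not increase under a Markov kernel. So Theorem \ref{ThmCoupling} shows that, for every $t>0$, the map $y\mapsto\mcS_t(y,\cdot)$ on $H^2$ is continuous at each regular point. Let now $x_n\to x$ in $H^{3/4}$. For $s<t$,
$$
\big\|\mcS_t(x_n,\cdot)-\mcS_t(x,\cdot)\big\|_\TV\leq\bbE\big\|\mcS_{t-s}(u^{x_n}_s,\cdot)-\mcS_{t-s}(u^x_s,\cdot)\big\|_\TV.
$$
On $\{s<\tau^x\}$, Lemma \ref{LemLocal}(a) gives $u^{x_n}_s\to u^x_s$ in $H^2$. For almost every $s$ the limit is almost surely regular on this event, by Step 1 and Fubini's theorem. The upper limit of the left hand side is then at most $\bbP(\tau^x\leq s)$. Sending $s$ to $0$, we see that $x\mapsto\mcS_t(x,\cdot)$ is continuous in total variation on $H^{3/4}$.

\step{Step 3 -- Continuity for the Markov solutions.} Let $x_n\to x$ in $V$, and let $s<t$ be non-exceptional in (M1) for $x$ and all the $x_n$. By (M1) and (M3),
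$$
\big\|\mcP_t(x_n,\cdot)-\mcP_t(x,\cdot)\big\|_\TV\leq\big\|\mcS_s(x_n,\cdot)-\mcS_s(x,\cdot)\big\|_\TV+\mcS_s(x_n,\{\dagger\})+\mcS_s(x,\{\dagger\}).
$$
By Step 2 the right hand side converges to $2\,\bbP(\tau^x\leq s)$, which is arbitrarily small.

If $d=2$ and $x_n\to x$ only in $H$, the classical energy estimate for the difference of two solutions gives $u^{x_n}\to u^x$ in $L^2(0,t;V)$ almost surely \cite[Chapter 2]{KS}. We have
$$
\big\|\mcP_t(x_n,\cdot)-\mcP_t(x,\cdot)\big\|_\TV\leq\frac1t\int_0^t\bbE\big\|\mcP_{t-s}(u^{x_n}_s,\cdot)-\mcP_{t-s}(u^x_s,\cdot)\big\|_\TV\,ds.
$$
The bounded integrand tends to $0$ in measure by the continuity on $V$, which concludes the proof.
\end{proof}

The following consequences were obtained in \cite{FR,Rom08} for non-degenerate noises with polynomial decay.

\begin{cor}
Assume \emph{(H1)} and that $\mcZ$ is finite.
\begin{itemize}
\item[(a)] The restrictions to $H$ of the measures $\mcS_t(x,\cdot)$, for $x\in V$ and $t>0$, are all equivalent. They are equivalent to the invariant measure of every Markov solution.
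\item[(b)] Either $\tau^x=\infty$ almost surely for all $x\in V$, or $\bbP(\tau^x\leq t)>0$ for all $x\in V$ and all $t>0$.
\end{itemize}
\end{cor}

\begin{proof}
Let $\Gamma$ be a Borel subset of $H$, or $\Gamma=\{\dagger\}$, and suppose that $\mcS_t(x,\Gamma)>0$ for some pair $(t,x)$. By the Markov property, for every $s<t$ there is $y\in H^2$ with $\mcS_s(y,\Gamma)>0$. (For $\Gamma=\{\dagger\}$, no solution could blow up otherwise.) By Step 2 above, this inequality holds on a non-empty open subset of $H^2$. Proposition \ref{PropAccess} then gives $\mcS_{t'}(x',\Gamma)>0$ for all $x'$ and all $t'>s$. Since $s$ is arbitrary, this proves (b) and the first part of (a).

An invariant measure $\mu$ has a finite second moment, so it is carried by $V$ in view of (M2). By (M3) it dominates the restriction of $\mu\mcS_s$ to $H$. The mass of the latter tends to $1$ as $s$ goes to $0$, and the second part of (a) follows.
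\end{proof}

The next two sections supply the three results that were used without proof in Section \ref{SectionUniqueness}.

\section{Damping the difference of two solutions}\label{SectionDamping}

The drift cannot act on $\sfU w$. Instead it pushes $\sfF w$ towards a target, which depends linearly on $\sfU w$ and is chosen so that its interaction with the flow damps $\sfU w$.

\begin{thm}\label{ThmDamping}
Let $x\in H^2$ be regular. There are constants $\eta>0$ and $K,\gamma_0,C_0\geq1$ and, for each $\gamma\geq\gamma_0$, a bounded linear map $\mcY_\gamma:H\to\sfF H$ and a quadratic form $\mcV_\gamma$ on $H$, with the following properties.
\begin{itemize}
\item[(a)] One has $|\mcY_\gamma w|^2\leq\mcV_\gamma(w)\leq C_0\gamma^2|w|^2$, $\|w\|_{-1}^2\leq C_0\mcV_\gamma(w)$ and $\mcV_{2\gamma}\leq C_0\mcV_\gamma$.
\item[(b)] Let $u,v$ be continuous paths in $H^2$ that stay within $\eta$ of $x$ in $H^2$. If $w=v-u$ solves
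$$
\dot w+Aw+B(u,w)+B(w,v)=h,\qquad h=-K\gamma\,\Pi_{K\gamma}\mcY_\gamma w,
$$
then $\frac{d}{dt}\mcV_\gamma(w)\leq-\frac\gamma2\mcV_\gamma(w)$.
\end{itemize}
\end{thm}

\begin{proof}
The constants $C$ below depend on $x$, but not on $\gamma$ or $K$.

\step{Step 1 -- The change of variables.} An integration by parts gives
\begin{equation}\label{EqAdjoint}
\mcD_x^*\zeta=-\sfP\big[(\nabla\phi+\nabla\phi^{\top})\,x\big],\qquad\phi=A^{-1/2}\zeta.
\end{equation}
In dimension $d\leq3$, multiplication by an $H^2$ function is bounded on $L^2$ and on $H^1$. So $\mcD_x$ and $\mcD_x^*$ are bounded on $H$ and on $V$. With the constant $c$ of \eqref{EqRegular}, set
$$
R=c^{-2}\,\sfF\mcD_x^*\sfU.
$$
Then $R$ and $R^*$ are bounded on $H$ and on $V$, and $\langle\mcD_xR\zeta,\zeta\rangle\geq|\zeta|^2$ for $\zeta\in\sfU H$. Define
$$
\zeta=\gamma A^{-1/2}\sfU w,\qquad y=\mcY_\gamma w=\sfF w-R\zeta,\qquad\mcV_\gamma(w)=|y|^2+b\,|\zeta|^2,
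$$
where the constant $b\geq1$ is chosen below. We have
\begin{equation}\label{EqDecomposition}
w=y+R\zeta+\gamma^{-1}A^{1/2}\zeta.
\end{equation}
Doubling $\gamma$ changes $(\zeta,y)$ into $(2\zeta,y-R\zeta)$. These two remarks give (a).

Write $\mcD w=A^{-1/2}(B(u,w)+B(w,v))$. Since $B$ is in divergence form, the operator norm of $\mcD-\mcD_x$ on $H$ is at most $\|u-x\|_{L^\infty}+\|v-x\|_{L^\infty}$. We can thus fix $\eta\leq1$ so that
$$
|\mcD w|\leq C|w|,\qquad\langle\mcD R\zeta,\zeta\rangle\geq\tfrac34|\zeta|^2.
$$
As $\sfU h=0$, the equation for $w$ becomes
\begin{align*}
\dot\zeta&=-A\zeta-\gamma\,\sfU\mcD w,\\
\dot y&=-Ay+h-AR\zeta+RA\zeta-\sfF A^{1/2}\mcD w+\gamma R\mcD w.
\end{align*}

\step{Step 2 -- The energy estimates.} Insert \eqref{EqDecomposition} in the first equation to get
$$
\frac12\frac{d}{dt}|\zeta|^2\leq-\|\zeta\|^2-\frac34\gamma|\zeta|^2+C\gamma|y|\,|\zeta|+C\|\zeta\|\,|\zeta|.
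$$
For $\gamma\geq\gamma_0$ large enough, Young's inequality gives
\begin{equation}\label{EqZeta}
\frac12\frac{d}{dt}|\zeta|^2\leq-\frac34\|\zeta\|^2-\frac\gamma2|\zeta|^2+C_1\gamma|y|^2.
\end{equation}
In the second equation we use the boundedness of $R$ and $R^*$ on $V$, and obtain
$$
\frac12\frac{d}{dt}|y|^2\leq-\|y\|^2-K\gamma|\Pi_{K\gamma}y|^2+C\big(\|\zeta\|+|w|\big)\|y\|+C\gamma|w|\,|y|.
$$
By \eqref{EqDecomposition} we have $|w|\leq|y|+C|\zeta|+\gamma^{-1}\|\zeta\|$. The last two terms are therefore at most
$$
\tfrac12\|y\|^2+C_1\big(\|\zeta\|^2+\gamma|\zeta|^2+\gamma|y|^2\big),
$$
after increasing $C_1\geq1$ if necessary. Since $\frac12\|y\|^2+K\gamma|\Pi_{K\gamma}y|^2\geq\frac12K\gamma|y|^2$, we arrive at
\begin{equation}\label{EqY}
\frac12\frac{d}{dt}|y|^2\leq-\frac{K\gamma}2|y|^2+C_1\big(\|\zeta\|^2+\gamma|\zeta|^2+\gamma|y|^2\big).
\end{equation}
Choose $b=4C_1$, then $K=2C_1(1+b)+1$. Adding $b$ times \eqref{EqZeta} to \eqref{EqY} gives
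$$
\frac12\frac{d}{dt}\mcV_\gamma(w)\leq-\frac\gamma2|y|^2-\frac{b\gamma}4|\zeta|^2\leq-\frac\gamma4\mcV_\gamma(w).\qedhere
$$
\end{proof}

\section{Reaching the unforced modes}\label{SectionUnforced}

We assume (H1) and (H2) in this section. Denote by $\mcE$ the space of trigonometric polynomials in $\sfF H$. It is contained in the range of $Q$.

\subsection{A regular point}

Let $(m_j^*)$ be the basis of $\bbR^d$ dual to $(m_j)$, and set $\alpha_j=m_{j+1}^*$, with indices taken modulo $d$. The $\alpha_j$ form a basis, and $\alpha_j\cdot m_j=0$. Define
$$
a=\sum_{j=1}^da_j,\qquad a_j(\xi)=2\alpha_j\cos(m_j\cdot\xi).
$$
By (H2) the modes $m_j$ are forced, so $a_j\in\mcE$. Note also that $B(a_j,a_j)=0$. The next proof uses a triad computation of the kind found in \cite{Rom04}.

\begin{prop}\label{PropRegular}
The operator $\mcD_a^*$ sends each mode $k\in\mcZ$ to the forced modes $k\pm m_j$. The operator $\sfU\mcD_a\sfF\mcD_a^*$ is a matrix-valued Fourier multiplier on $\sfU H$, bounded below by a positive constant. In particular $a$ is regular.
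\end{prop}

\begin{proof}
We complexify. Let $k\in\mcZ$ and $\zeta=|k|\varphi\,e^{ik\cdot\xi}$, with $\varphi\cdot k=0$. By \eqref{EqAdjoint}, the Fourier coefficients of $\mcD_a^*\zeta$ sit at the frequencies $l=k\pm m_j$. They are equal to
\begin{equation}\label{EqSymbol}
-i\,\sfP_l\big[(\alpha_j\cdot k)\varphi+(\alpha_j\cdot\varphi)k\big],
\end{equation}
where $\sfP_l$ is the projection on $l^\perp$. By (H2) these frequencies are non-zero and forced, and different $k\in\mcZ$ give disjoint sets of frequencies. So the operator of the statement is a multiplier. It remains to bound the family \eqref{EqSymbol} from below by $c|k|\,|\varphi|$.

We have $\sfP_lk=\mp\sfP_lm_j$ and $l\cdot\varphi=\pm m_j\cdot\varphi$. So \eqref{EqSymbol} equals $-i(\alpha_j\cdot k)\varphi+O(|\varphi|)$ for large $k$. As the $\alpha_j$ form a basis, the bound holds for all but finitely many $k$.

For the other $k$ it suffices to check injectivity in $\varphi$. Choose $j$ with $\alpha_j\cdot k\neq0$. Since $|k+m_j|^2+|k-m_j|^2>2|m_j|^2$, we can choose the sign so that $|l|\neq|m_j|$. If \eqref{EqSymbol} vanishes, then
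$$
(\alpha_j\cdot k)\varphi+(\alpha_j\cdot\varphi)k=s\,l
$$
for some scalar $s$. The scalar product with $\alpha_j$ gives $s=2\alpha_j\cdot\varphi$. The scalar product with $k$ then gives
$$
0=(\alpha_j\cdot\varphi)\big(|k|^2-2\,l\cdot k\big)=(\alpha_j\cdot\varphi)\big(|m_j|^2-|l|^2\big).
$$
So $\alpha_j\cdot\varphi=0$ and $s=0$, whence $\varphi=0$.
\end{proof}

\subsection{Accessibility}

Results of the following type go back to Agrachev \& Sarychev \cite{AS} and Shirikyan \cite{Shi}. We give a proof in our setting, by the scaling argument of Glatt-Holtz, Herzog \& Mattingly \cite{GHM}.

\begin{prop}\label{PropAccess}
One has $\mcS_t(x,O)>0$ for all $x\in H^{3/4}$, all $t>0$ and all non-empty open sets $O\subset H^2$.
\end{prop}

\begin{proof}
Call \emph{control} a step function $h$ with values in $\mcE$. The path $z^h$ is in the Cameron--Martin space of $z$, hence in the support of its law in $C([0,t];H^2)$. By Lemma \ref{LemLocal}(a), it is enough to find a control such that $S(x,z^h)$ lives beyond time $t$ and is in $O$ at that time.

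Let $\mcA$ be the set of $p\in H^2$ with the following property: for all $y\in H^2$ and $\epsilon>0$, some control of duration less than $\epsilon$ steers $y$ to within $\epsilon$ of $y+p$ in $H^2$. The set $\mcA$ is closed. It is stable under addition, by the continuity of the solution map. We show that $\mcA=H^2$.

\smallskip

{\it -- The forced modes.} For $p\in\mcE$ take $h=p/\delta$ on $[0,\delta]$. The path $z^h$ is bounded in $H^2$ uniformly in $\delta$, and $z^h_\delta\to p$ as $\delta\to0$. Lemma \ref{LemLocal}(b) gives $p\in\mcA$.

\smallskip

{\it -- The quadratic terms.} Let $\phi\in\mcE$. We claim that $-B(\phi,\phi)\in\mcA$. We may assume that $y$ is smooth, as this is achieved by a short uncontrolled evolution. On $[0,\delta]$ set
$$
\bar u_s=y+\delta^{-1/2}\phi-\frac s\delta\,B(\phi,\phi).
$$
Both $\bar u$ and $\partial_s\bar u+A\bar u+B(\bar u,\bar u)$ are $O(\delta^{-1/2})$ in every Sobolev norm. Let $\bar u+\varrho$ be the uncontrolled solution started from $\bar u_0$. In the $H^2$ energy estimate for $\varrho$, the top order part of $\bar u\cdot\nabla\varrho$ does not contribute, since $\bar u$ is divergence free. The term $B(\varrho,\varrho)$ contributes at most $C\|\varrho\|_2^2\|\varrho\|_3$. Using the dissipation we get
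$$
\frac d{ds}\|\varrho\|_2^2\leq C\delta^{-1/2}\big(1+\|\varrho\|_2^2\big)+C\|\varrho\|_2^4,\qquad\varrho_0=0.
$$
For small $\delta$ the solution thus lives beyond time $\delta$, and $\|\varrho_\delta\|_2^2\leq C\delta^{1/2}$. To prove the claim, add $\delta^{-1/2}\phi$ to $y$ using the previous point, wait for a time $\delta$, and subtract $\delta^{-1/2}\phi$.

\smallskip

{\it -- The unforced modes.} Take $\phi=na_j-n^{-1}w$ with $w\in\mcE$, and let $n$ go to infinity. Since $B(a_j,a_j)=0$, we obtain $B(a_j,w)+B(w,a_j)\in\mcA$. Summing over $j$ gives $A^{1/2}\mcD_aw\in\mcA$. The forced part of this trigonometric polynomial can be subtracted, so $A^{1/2}\sfU\mcD_aw\in\mcA$. Take $w=\sfF\mcD_a^*\zeta$, with $\zeta$ a trigonometric polynomial in $\sfU H$. By Proposition \ref{PropRegular} we obtain in this way all the trigonometric polynomials in $\sfU H$. Hence $\mcA=H^2$.

\smallskip

To conclude, choose a control of duration less than $t/2$ that steers a neighbourhood of $0$ into $O$. After a short uncontrolled evolution, $x$ is in $H^2$. It can then be steered arbitrarily close to $0$ before time $t/2$. As $0$ is an equilibrium, the solution can wait near it until the moment when the first control has to be applied.
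\end{proof}

\section{How smooth the noise can be}\label{SectionLimit}

Suppose that all the modes are forced. The Stokes equation is strong Feller at all positive times if and only if $\log(1/q_k)=o(|k|^2)$; see \cite[Chapter 9]{DZ}. Assumption (H1) is slightly stronger. It allows $\omega(\lambda)=\lambda/(\log\lambda)^{1+\epsilon}$ at infinity, but not $\lambda/\log\lambda$. When $\mcZ$ is empty, our coupling only uses a bound on the operator $\mcD$, so it applies to any bounded linear perturbation of the Stokes equation. In that class the logarithm cannot be gained. The construction below is in the spirit of Miller's counterexamples to unique continuation \cite{Mil}.

\begin{prop}
Let $q_k=\exp(-|k|^2/\log|k|^2)$ for $|k|\geq2$, and $q_k=1$ otherwise. There is a deterministic, strongly continuous family of operators $M(t)$ on $H$, of norm at most $1$, such that the solutions of
$$
du+Au\,dt=M(t)u\,dt+Q\,dW
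$$
satisfy $\sup_{|x|\leq\epsilon}\big\|\mathrm{Law}(u^x_T)-\mathrm{Law}(u^0_T)\big\|_\TV=1$ for all $T>0$ and $\epsilon>0$.
\end{prop}

\begin{proof}
Let $n$ be a large odd integer. For $j\geq0$ let $f_j\in H$ be a unit vector with wave vectors $\pm(2^jn,0,\dots)$, and set
$$
\lambda_j=4^jn^2,\qquad\omega_j=\frac{\lambda_j}{\log\lambda_j},\qquad\delta_j=\frac1{8\log\lambda_j}.
$$
Since $\sum\delta_j=\infty$, consecutive intervals $I_j$ of length $\delta_j$ cover $\bbR_+$. Let $\ell$ be the convex function with $\ell(0)=0$ and slope $\lambda_j$ on $I_j$. Let $\ell_j$ be the affine function equal to $\ell$ on $I_j$. Choose smooth functions $0\leq\chi_j\leq1$, equal to $1$ within $\delta_j$ of $I_j$ and to $0$ at distance more than $2\delta_j$ from it, with $|\chi_j'|\leq2/\delta_j$. Define the locally finite sum
$$
\psi_t=\sum_{j\geq0}\chi_j(t)\,e^{\ell_j(t)}f_j\qquad(t\geq0).
$$
We have $|\psi|\geq e^\ell$. On the support of $\chi_j'$ we have $\ell-\ell_j\geq\frac34\lambda_j\delta_j$. So, for $n$ large,
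$$
|\dot\psi-A\psi|\leq e^\ell\sum_j\frac2{\delta_j}\,e^{-3\omega_j/32}\leq|\psi|.
$$
Since $\omega_{j+1}\geq2\omega_j$, on the support of $\chi_j$ we have $\ell_j\leq\frac18\sum_{i\leq j}\omega_i+\frac14\omega_j\leq\frac12\omega_j$. Hence $|Q\psi_t|\leq\sum_je^{-\omega_j/2}$, which tends to $0$ as $n$ goes to infinity.

The rank one operator $M_n(t)$ defined by $M_n^*=|\psi|^{-2}\langle\cdot,\psi\rangle\,(A\psi-\dot\psi)$ has norm at most $1$. Different odd integers $n$ involve disjoint sets of modes, so we can let $M$ be the direct sum of the $M_n$. Then $\dot\psi=A\psi-M^*\psi$, and
$$
\langle u^x_T,\psi_T\rangle=\langle x,\psi_0\rangle+\int_0^T\langle Q\psi_t,dW_t\rangle.
$$
This Gaussian variable has mean $\epsilon$ for $x=\epsilon f_0$ and mean $0$ for $x=0$. Its variance tends to $0$ as $n$ goes to infinity, which proves the statement.
\end{proof}

\appendix
\section{An elementary result on strong solutions}

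We record the form of the classical local theory that is used above. For a continuous path $z$ in $H^2$ with $z_0=0$, consider the equation
\begin{equation}\label{EqMild}
u_t=e^{-tA}x+z_t-\int_0^te^{-(t-r)A}B(u_r,u_r)\,dr.
\end{equation}
Paths are given the topology of locally uniform convergence.

\begin{lem}\label{LemLocal}
For $x\in H^{3/4}$, Equation \eqref{EqMild} has a unique maximal solution $u=S(x,z)$ in $C([0,\tau);H^{3/4})$.
\begin{itemize}
\item[(a)] The set of triples $(t,x,z)$ with $0<t<\tau$ is open. On this set $u_t$ is a continuous function of $(t,x,z)$ with values in $H^2$. If $z=0$, then $u_t$ is smooth for $t>0$.
\item[(b)] If $x\in H^2$, then $u\in C([0,\tau);H^2)$. For each $r>0$ there are $T_r,C_r>0$ such that, if $t\leq T_r$ and $\|x\|_2+\sup_{[0,t]}\|z\|_2\leq r$, then $\tau>t$ and $\|u_t-e^{-tA}x-z_t\|_2\leq C_r\sqrt t$.
\end{itemize}
\end{lem}

\begin{proof}
The product rules in Sobolev spaces give
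$$
\|B(u,v)\|_{2s-5/2}\leq C\|u\|_s\|v\|_s\quad\big(\tfrac34\leq s<\tfrac32\big),\qquad\|B(u,v)\|_{s-1}\leq C\|u\|_s\|v\|_s\quad\big(s>\tfrac32\big).
$$
The heat semigroup gains $\beta<2$ derivatives at the integrable cost $t^{-\beta/2}$. On a short interval $[0,T]$, the right hand side of \eqref{EqMild} is therefore a contraction on a ball of $C([0,T];H^s)$. The small factor is $T^{1/8}$ for $s=3/4$, and $T^{1/2}$ for $s=2$. This gives existence, uniqueness, the openness statement, continuous dependence in $H^{3/4}$, and the estimate in (b). Away from time $0$, the same bounds raise the regularity of solutions and of their differences through the exponents $\frac34,\frac78,\frac98,\frac{13}8,2$, and indefinitely if $z=0$. The remaining statements follow.
\end{proof}

\end{document}
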